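\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bD}{\mathbf{D}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title[Localization implies stability]{Localization implies stability: multiresolution bases without regularity, and sparse compression of non-self-adjoint operators}
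\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compactly supported multiresolution basis of bounded local dimension is a Riesz basis as soon as it is stable on each level separately. No smoothness, vanishing moments, self-similarity or orthogonality is assumed. The result holds in $L^2$ of an arbitrary measure and in energy norms of any order with arbitrary nonnegative coefficients, and the Riesz bounds depend only on single-level constants. In particular, a complete local biorthogonal wavelet system is a Riesz basis if and only if its projections and dual wavelets are uniformly bounded. Thus the Jackson and Bernstein hypotheses of the classical stability theory can be dropped. By the same method, every coercive elliptic operator of order $2k$ with complex bounded measurable coefficients is diagonalized by two exponentially localized Riesz bases of the energy space. Their truncations compress the solution operator at the optimal rate $O(h^{2k})$.
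\end{abstract}

\maketitle

\section{Introduction}

\subsection{Objectives and setting}

This paper asks when localized functions, built on many scales, form one well-conditioned basis. The question comes from the compression of operators
\begin{equation}\label{eq:L}
\cL u=\sum_{|\sigma|,|\gamma|\le k}(-1)^{|\sigma|}D^\sigma(a_{\sigma\gamma}(x)D^\gamma u)
\end{equation}
with rough coefficients. For self-adjoint, strongly elliptic $\cL$ and a mesh of size $h$, Hou and Zhang \cite{HZ} constructed exponentially localized energy minimizers that approximate $\cL^{-1}$ with the optimal error $O(h^{2k})$.

To obtain all ranks from one basis, to threshold coefficients, or to precondition, one needs a family $\{\psi_\lambda\}$ that runs through all levels $|\lambda|=0,1,2,\dots$ and satisfies
\begin{equation}\label{eq:riesz}
C^{-1}\sum_\lambda|c_\lambda|^2\le\Big\|\sum_\lambda c_\lambda\psi_\lambda\Big\|^2\le C\sum_\lambda|c_\lambda|^2
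\end{equation}
with $C$ independent of the number of levels. For exact energy minimizers, different levels are orthogonal, and \eqref{eq:riesz} reduces to an estimate on one level \cite{Ow,OS}. Orthogonality is lost if the minimizers are replaced by compactly supported functions, if the norm is changed, or if $\cL$ is not self-adjoint.

What one can usually still check is stability on each level: the coefficient functionals, and the projections $P_j$ that keep the levels below $j$, are uniformly bounded. This is necessary for \eqref{eq:riesz}. In a general Hilbert space it is not sufficient, because conditional Schauder bases exist \cite{Ba}. Our question is whether it becomes sufficient when the basis is localized.

\subsection{Summary of the results}

We show that it does, in two settings.
\begin{enumerate}
\item[1.] \emph{Compact supports and an arbitrary local norm} (Theorem~\ref{thm:main}). Every local multiresolution family that is stable on each level satisfies \eqref{eq:riesz}. The norm may be that of $L^2(\mu)$ for any measure $\mu$, or the energy norm of \eqref{eq:L} for any positive semidefinite coefficient matrix. The measure and the coefficients affect $C$ only through the single-level constant.
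\item[2.] \emph{A criterion for wavelets} (Corollary~\ref{cor:wavelets}). As a special case, we obtain a necessary and sufficient condition for a local biorthogonal wavelet system to be a Riesz basis. It holds whenever the primal and dual scaling functions and wavelets have bounded norms.
\item[3.] \emph{Exponential tails and non-self-adjoint operators} (Theorem~\ref{thm:pde}). If \eqref{eq:L} is coercive with complex $L^\infty$ coefficients, then
\[
\cL^{-1}f=\sum_\lambda(f,\tilde\psi_\lambda)\,\psi_\lambda ,
\]
where $\{\psi_\lambda\}$ and $\{\tilde\psi_\lambda\}$ are exponentially localized Riesz bases of $H_0^k(D)$. Truncation at any level is optimal for its rank, up to a constant.
\end{enumerate}
The last result also says something about self-adjoint operators: the whole multilevel energy-minimizing basis is a Lipschitz function of the coefficients in $L^\infty$ (Corollary~\ref{cor:lip}).

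\subsection{The approach}

On a cube $R$, let $V_R$ be a space of coarse functions and let $\Pi_R$ be the orthogonal projection onto a space $W_R$ of fine functions. We study the minimizer $g_R(s)$ of
\begin{equation}\label{eq:penalty}
\|f-g\|_{L^2(R)}^2+s\,\|\Pi_R(f-g)\|^2,\qquad g\in V_R .
\end{equation}
When cubes are subdivided, the coarse space grows and the fine space shrinks. For $s>0$ both changes lower the minimum, so the increments of $g_R(s)$ are square summable.

The value of interest is $s=-1$, where $g_R(s)$ becomes the oblique projection onto $V_R$ along $W_R$. There the monotonicity fails. However, locality makes each increment a rational function of $s$ of bounded degree, and stability on one level keeps its poles away from $-1$. Hence the estimate for $s>0$ extrapolates to $s=-1$. Overlapping supports are then handled by shifting the cubes at random.

\subsection{Comparison with earlier work}

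The general stability theory for multiscale bases is due to Dahmen \cite{Da}; see also \cite{DS}. It adds to the boundedness of the $P_j$ Jackson and Bernstein inequalities of positive order for both the primal and the dual spaces. Stable completions \cite{CDP} and the lifting scheme \cite{Sw} produce local biorthogonal systems for irregular grids and general measures, but they do not supply these inequalities. Theorem~\ref{thm:main} shows that none of them is needed.

Several special cases were known, each through additional structure. They include systems generated by translations and dilations \cite{CD}, regular wavelets with a scalar weight \cite{Le}, the Haar system adapted to an accretive function \cite{CJS}, and the Haar system with a matrix $A_2$ weight \cite{TV}. Without locality, the available bounds grow like a power of the number of levels; see Feischl \cite{Fe} for Galerkin projections.

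Exponentially decaying bases for rough operators were developed in \cite{MP,Ow,HZ}, and the local approximation on a single scale was recently sharpened in \cite{HMP}. Petrov--Galerkin versions on a single scale are well known \cite{AHP}. Accordingly, the decay and the compression rate in Theorem~\ref{thm:pde} follow familiar lines, and the new assertion is the Riesz property.

That property is closely tied to the Kato square root problem, which was solved on $\R^d$ in \cite{AHLMT,AHMT}; see Remark~\ref{rem:kato}. Adapted wavelets were used for this problem in one dimension in \cite{AT}. Our proof does not use its solution.

Two ideas are borrowed from harmonic analysis. Culiuc and Treil \cite{CT}, following a suggestion of Nazarov and an argument in \cite{NPTV}, proved the matrix Carleson embedding theorem by extrapolating a rational function from $s>0$ to $s=0$. This is the closest predecessor of Lemma~\ref{lem:tree}. We add the variational problem \eqref{eq:penalty} for two nested families of spaces, and the continuation to $s=-1$. Random grids with good and bad indices come from Nazarov, Treil and Volberg \cite{NTV}.

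\medskip
Section~\ref{sec:frame} sets up the framework and states the main theorem. Section~\ref{sec:tree} proves the extrapolation lemma. It is applied to compactly supported bases in Section~\ref{sec:compact} and to elliptic operators in Section~\ref{sec:pde}. Examples and concluding remarks follow, and the appendices contain proofs of standard type.

\section{Local multiresolution bases}\label{sec:frame}

\subsection{Local norms and local families}

Distances in $\R^d$ are measured in the maximum norm. We write $Q(x,t)$ for the closed cube with center $x$ and radius $t$, and $S^t=\{x:\dist(x,S)\le t\}$.

Let $\mu$ be a $\sigma$-finite Borel measure on $\R^d$. Put $X=L^2(\mu;\C^M)$ and $\|u\|_S=\|1_Su\|$. Energy norms are included in this setting. Indeed, let $\bD u=(D^\sigma u)_{|\sigma|\le k}$, and suppose that $A(x)=(a_{\sigma\gamma}(x))$ is measurable and positive semidefinite. Then $\|A^{1/2}\bD u\|_S^2$ is the energy of $u$ in $S$.

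Fix $0<\rho<1$ and scales $h_j>0$ with $h_{j+1}\le\rho h_j$ for $j\ge0$. Let $\{\psi_\lambda\}$ be a countable family of linearly independent unit vectors in $X$, each with a level $|\lambda|\ge0$. Let $V$ be its algebraic span. For $u=\sum c_\lambda(u)\psi_\lambda\in V$, put
\[
P_ju=\sum_{|\lambda|<j}c_\lambda(u)\psi_\lambda,\qquad V_j=P_jV .
\]

\begin{definition}\label{def:local}
The family is \emph{local}, with constant $r$, if the following hold.
\begin{itemize}
\item[(L1)] Each $\psi_\lambda$ vanishes outside a cube $Q_\lambda=Q(x_\lambda,h_{|\lambda|})$, and no point lies in more than $r$ of the cubes $Q_\lambda$ of one level.
\item[(L2)] For all $x$ and $j$, the restrictions of $V_j$ to $Q(x,h_j)$ form a space of dimension at most $r$.
\end{itemize}
It is \emph{stable on each level}, with constant $K$, if the following hold for all $u\in V$.
\begin{itemize}
\item[(S1)] $|c_\lambda(u)|\le K\|u\|_{Q_\lambda}$ for all $\lambda$.
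\item[(S2)] $\|P_ju\|_S\le K\|u\|_{S^{h_j}}$ for all $j$ and all Borel sets $S$.
\end{itemize}
\end{definition}

Condition (L2) holds when $V_j$ is spanned by scaling functions with supports of size $O(h_j)$, boundedly many per cell. In an energy norm, (S2) is the usual local stability estimate for a quasi-interpolation operator.

\subsection{The stability theorem}

\begin{theorem}\label{thm:main}
A local family that is stable on each level satisfies \eqref{eq:riesz}, with $C$ depending only on $d$, $\rho$, $r$ and $K$. It is therefore a Riesz basis of its closed span.
\end{theorem}

For an energy norm, this says that the diagonally scaled stiffness matrix has condition number at most $C^2$. No bound on the number of levels or on the coefficients is required. The proof is in Section~\ref{sec:compact}.

Now consider a \emph{local biorthogonal wavelet system} in $X$. By this we mean unit vectors $\psi_\lambda$ satisfying (L1), together with vectors $\tilde\psi_\lambda\in X$ that vanish outside $Q_\lambda$, such that $(\psi_\nu,\tilde\psi_\lambda)=\delta_{\nu\lambda}$ and
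\begin{equation}\label{eq:single}
P_ju:=\sum_{|\lambda|<j}(u,\tilde\psi_\lambda)\psi_\lambda=\sum_\alpha(u,\tilde\phi_{j,\alpha})\phi_{j,\alpha},\qquad u\in X .
\end{equation}
Here the scaling functions $\phi_{j,\alpha},\tilde\phi_{j,\alpha}\in X$ vanish outside a common set of diameter at most $h_j$, and each $Q(x,h_j)$ meets at most $r$ of these sets.

\begin{corollary}\label{cor:wavelets}
A local biorthogonal wavelet system satisfies \eqref{eq:riesz} if
\begin{equation}\label{eq:crit}
\sup_j\|P_j\|<\infty\qquad\text{and}\qquad\sup_\lambda\|\tilde\psi_\lambda\|<\infty .
\end{equation}
If the $\psi_\lambda$ are complete in $X$, then \eqref{eq:crit} is also necessary. The first condition in \eqref{eq:crit} holds whenever $\sup_{j,\alpha}\|\phi_{j,\alpha}\|\,\|\tilde\phi_{j,\alpha}\|<\infty$.
\end{corollary}

\begin{proof}
Equation \eqref{eq:single} gives (L2) and the identity $1_SP_ju=1_SP_j(1_{S^{h_j}}u)$. Hence \eqref{eq:crit} implies (S1) and (S2), and Theorem~\ref{thm:main} applies. Conversely, a Riesz basis has uniformly bounded coordinate projections and coefficient functionals. Finally, bounded overlap gives $\|P_j\|\le r\sup_\alpha\|\phi_{j,\alpha}\|\|\tilde\phi_{j,\alpha}\|$.
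\end{proof}

\section{A square function estimate by extrapolation}\label{sec:tree}

Let $\cR_0,\dots,\cR_J$ be countable Borel partitions of a fixed subset of $\R^d$. Assume that each $R\in\cR_j$ with $j<J$ is the union of finitely many sets $R'\in\cR_{j+1}$. We call these its children and write $R'\prec R$. A set that occurs in several partitions counts as a different node in each.

For every $R$, let $V_R$ and $W_R$ be closed subspaces of $X$ whose elements vanish outside $R$, and assume
\begin{equation}\label{eq:nest}
1_{R'}V_R\subset V_{R'},\qquad W_{R'}\subset W_R\qquad(R'\prec R).
\end{equation}
Let $E_R$ and $\Pi_R$ be the orthogonal projections of $X$ onto $V_R$ and $W_R$. The operator $M_R=E_R\Pi_R|_{V_R}$ is self-adjoint on $V_R$, and $0\le M_R\le I$.

Fix $f\in X$ and $\theta\in\{0,1\}$. For $s>-1$, let $g_R(s)\in V_R$ be the unique solution of
\begin{equation}\label{eq:normal}
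E_R\big[(g-f)+s\,\Pi_R(g-\theta f)\big]=0 .
\end{equation}
For nodes with children, put
\[
G_R(s)=\Big(\Pi_R-\sum_{R'\prec R}\Pi_{R'}\Big)(\theta f-g_R(s)).
\]

\begin{lemma}\label{lem:tree}
Let $0<\kappa\le1$. Suppose that the spectrum of every $M_R$ has at most $n$ points. Suppose that it lies in $[0,1-\kappa]$ if $\theta=0$, and in $[0,1-\kappa]\cup\{1\}$ if $\theta=1$. Then $g_R(s)$ and $G_R(s)$ have limits $g_R$ and $G_R$ as $s\downarrow-1$. The limit $g_R$ satisfies \eqref{eq:normal} with $s=-1$, and
\begin{equation}\label{eq:tree}
\sum_{j<J}\sum_{R\in\cR_j}\Big(\|G_R\|^2+\sum_{R'\prec R}\|g_{R'}-g_R\|_{R'}^2\Big)\le C(n,\kappa)\|f\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
First let $s\ge1$. By \eqref{eq:normal}, $g_R(s)$ minimizes
\[
I_R(g)=\|f-g\|_R^2+s\|\Pi_R(\theta f-g)\|^2
\]
over $V_R$. The spaces $W_{R'}$, $R'\prec R$, are mutually orthogonal subspaces of $W_R$. Hence
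\[
I_R(g_R(s))=s\|G_R(s)\|^2+\sum_{R'\prec R}I_{R'}(1_{R'}g_R(s)).
\]
By \eqref{eq:nest}, $1_{R'}g_R(s)\in V_{R'}$. Expanding the quadratic functional $I_{R'}$ about its minimizer gives
\[
I_{R'}(1_{R'}g_R(s))\ge I_{R'}(g_{R'}(s))+\|g_{R'}(s)-g_R(s)\|_{R'}^2 .
\]
We sum over all nodes and telescope, which yields
\begin{equation}\label{eq:positive}
\sum_{j<J}\sum_{R\in\cR_j}\Big(\|G_R(s)\|^2+\sum_{R'\prec R}\|g_{R'}(s)-g_R(s)\|_{R'}^2\Big)\le\sum_{R\in\cR_0}I_R(0)\le(1+s)\|f\|^2 .
\end{equation}

Next, let $F_t$ be the orthogonal projection of $X$ onto the eigenspace of $M_R$ for the eigenvalue $t$. Then
\[
g_R(s)=\sum_t\frac{F_t(f+s\theta\,\Pi_Rf)}{1+st}.
\]
The eigenspace for $t=1$ is $V_R\cap W_R$, so $F_1\Pi_R=F_1$. This eigenvalue is allowed only when $\theta=1$, and then its term is the constant $F_1f$.

Put $q_R(s)=\prod_{t\ne1}(1+st)$, the product over distinct eigenvalues. Then $q_Rg_R$ and $q_RG_R$ are $X$-valued polynomials in $s$ of degree at most $n$. Likewise, $q_Rq_{R'}(g_{R'}-1_{R'}g_R)$ is a polynomial of degree at most $2n$. Moreover,
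\[
q_R(-1)\ge\kappa^n,\qquad 1\le q_R(s)\le(2n+2)^n\quad(1\le s\le2n+1).
\]
In particular, the limits exist, and \eqref{eq:normal} passes to the limit. By Lagrange interpolation, every $X$-valued polynomial $p$ of degree at most $2n$ satisfies
\[
\|p(-1)\|^2\le C(n)\sum_{s=1}^{2n+1}\|p(s)\|^2 .
\]
Therefore each term in \eqref{eq:tree} is at most $C(n,\kappa)$ times the sum of the corresponding terms in \eqref{eq:positive} for $s=1,\dots,2n+1$. Summing over the nodes proves the lemma.
\end{proof}

\section{Stability across levels: the compactly supported case}\label{sec:compact}

In this section we prove Theorem~\ref{thm:main}. Fix a finite set $\Gamma$ of indices, all of level less than $J$. It suffices to prove \eqref{eq:riesz} for sums over $\Gamma$, with a constant independent of $\Gamma$ and $J$.

\subsection{Random grids and local spaces}

Choose an integer $m\ge1$ so large that $\eta=6d\,2^{-m}$ satisfies
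\begin{equation}\label{eq:eta}
\eta\le\tfrac12,\qquad 2r^2K^2\eta\,(1-\sqrt\rho)^{-2}\le\tfrac14 .
\end{equation}
Let $\ell_j$ be the integer power of $2$ with $2^mh_j\le\ell_j<2^{m+1}h_j$. Take $\omega$ uniformly distributed in $[0,\ell_0)^d$, and put
\[
\cR_j=\{\omega+\ell_j(z+[0,1)^d):z\in\Z^d\}.
\]
These partitions are nested. Let $Z_j$ be the union of the boundaries of the cubes in $\cR_j$, so that $Z_j\subset Z_{j+1}$.

An index $\lambda\in\Gamma$ of level $i\ge j$ is \emph{$j$-good} if $\dist(x_\lambda,Z_j)>3h_i$, and \emph{$j$-bad} otherwise. Considering one coordinate at a time, we get
\begin{equation}\label{eq:prob}
\mathbb P(\lambda\text{ is $j$-bad})\le6d\,h_i/\ell_j\le\eta\rho^{\,i-j}.
\end{equation}
We call $\lambda$ \emph{good} if it is $|\lambda|$-good. Each index is good with probability at least $1/2$.

For $R\in\cR_j$, let $\Gamma(R)$ be the set of $j$-good indices with $x_\lambda\in R$. For these indices $Q_\lambda\subset R$. Define
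\[
V_R=1_RV_j,\qquad W_R=\spn\{\psi_\lambda:\lambda\in\Gamma(R)\}.
\]
Since $\Gamma(R')\subset\Gamma(R)$ for $R'\prec R$, condition \eqref{eq:nest} holds. The cube $R$ is covered by $2^{md}$ cubes of radius $h_j$, so (L2) gives $\dim V_R\le n:=r2^{md}$.

\begin{lemma}\label{lem:angle}
There is $\kappa=\kappa(\rho,K)>0$ such that $M_R\le(1-\kappa)I$ for all $R$.
\end{lemma}

\begin{proof}
Let $R\in\cR_j$, $v\in V_j$, $w\in W_R$ and $z=v+w$. We claim that
\begin{equation}\label{eq:angle}
\|w\|\le C_0\|z\|_R,\qquad C_0=C_0(\rho,K).
\end{equation}
Put $d_R(x)=\dist(x,\R^d\setminus R)$. Divide the interior of $R$ into the layers
\[
S_j=\{d_R>2h_j\},\qquad S_i=\{2h_i<d_R\le2h_{i-1}\}\quad(i>j).
\]
For $\lambda\in\Gamma(R)$ we have $d_R>2h_{|\lambda|}$ on $Q_\lambda$. Hence $w$ vanishes outside the layers, and $P_iw=0$ on $S_i$ for every $i\ge j$. Since $P_iv=v$, it follows that $w=z-P_iz$ on $S_i$. By (S2),
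\[
\|w\|_{S_i}\le(1+K)\|z\|_{S_i^{h_i}} .
\]
On $S_i^{h_i}$ we have $d_R\ge h_i$, so this set lies in $R$. If $i>j$, we also have $d_R\le3h_{i-1}$ there. Thus the sets with indices $i<i'$ can meet only if $1\le3\rho^{\,i'-i-1}$, and their overlap is bounded in terms of $\rho$. Squaring and summing proves \eqref{eq:angle}.

Now take $g=1_Rv$ and $w=-\Pi_Rg$. Then \eqref{eq:angle} gives $\|g\|\le(1+C_0)\|g-\Pi_Rg\|$. Hence $(M_Rg,g)=\|\Pi_Rg\|^2\le(1-\kappa)\|g\|^2$ with $\kappa=(1+C_0)^{-2}$.
\end{proof}

So Lemma~\ref{lem:tree} applies for both values of $\theta$ and for every $\omega$, with a constant that depends only on $d,\rho,r,K$.

\subsection{The upper bound}

Let $f\in X$ and take $\theta=0$. Put $y_R=g_R-\Pi_Rg_R$. Then $y_R\perp W_R$, and \eqref{eq:normal} at $s=-1$ says that $E_Ry_R=E_Rf$. Define
\[
e_R=\sum_{R'\prec R}y_{R'}-y_R=\sum_{R'\prec R}(I-\Pi_{R'})(g_{R'}-1_{R'}g_R)-G_R .
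\]
By \eqref{eq:tree}, $\sum_R\|e_R\|^2\le C\|f\|^2$.

Let $\lambda$ be good, of level $j$, with $x_\lambda\in R\in\cR_j$. Then $\psi_\lambda\in W_R$, and $1_{R'}\psi_\lambda\in V_{R'}$ for each child $R'$. Therefore
\[
(f,\psi_\lambda)=\sum_{R'\prec R}(y_{R'},\psi_\lambda)=(e_R,\psi_\lambda),
\]
and so $|(f,\psi_\lambda)|\le\|e_R\|_{Q_\lambda}$. By (L1),
\[
\sum_{\lambda\text{ good}}|(f,\psi_\lambda)|^2\le Cr\|f\|^2 .
\]
Taking the expectation gives $\sum_{\lambda\in\Gamma}|(f,\psi_\lambda)|^2\le2Cr\|f\|^2$. By duality, this is the upper bound in \eqref{eq:riesz}.

\subsection{The lower bound}

Let $u=\sum_{\lambda\in\Gamma}c_\lambda\psi_\lambda$, and take $f=u$ and $\theta=1$. For $R\in\cR_j$, put
\[
b_R=1_Ru-g_R-\Pi_R(u-g_R),\qquad
\beta_j=\sum_{|\lambda|\ge j,\ \lambda\text{ $j$-bad}}c_\lambda\psi_\lambda .
\]
The vector $b_R$ is orthogonal to $W_R$. By \eqref{eq:normal} at $s=-1$, it is also orthogonal to $V_R$. Hence $\|b_R\|$ is the distance from $1_Ru$ to $V_R+W_R$. Since $1_R(u-\beta_j)\in V_R+W_R$, we get
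\begin{equation}\label{eq:resid}
\|b_R\|\le\|\beta_j\|_R .
\end{equation}

Choose $v\in V_j$ with $g_R=1_Rv$, and put
\[
z=u-v-\sum_{R'\prec R}\Pi_{R'}(u-g_R)\in V .
\]
The function $v$ contains only levels below $j$, and the last sum contains only levels above $j$. Thus $c_\lambda(z)=c_\lambda$ for $|\lambda|=j$. Also $1_Rz=b_R+G_R$. By (S1) and (L1),
\[
\sum_{\lambda\in\Gamma(R),\,|\lambda|=j}|c_\lambda|^2\le rK^2\|b_R+G_R\|^2 .
\]
Summing over $R$ and $j$, and using \eqref{eq:tree} and \eqref{eq:resid}, we obtain
\begin{equation}\label{eq:almost}
\sum_{\lambda\text{ good}}|c_\lambda|^2\le C\|u\|^2+2rK^2\sum_j\|\beta_j\|^2 .
\end{equation}

Let $a_i^2=\sum_{|\lambda|=i}|c_\lambda|^2$. By (L1), \eqref{eq:prob} and Minkowski's inequality,
\[
\big(\mathbb E\|\beta_j\|^2\big)^{1/2}\le\sum_{i\ge j}(r\eta\rho^{\,i-j})^{1/2}a_i .
\]
Young's inequality then gives $\mathbb E\sum_j\|\beta_j\|^2\le r\eta(1-\sqrt\rho)^{-2}\sum_ia_i^2$. We take the expectation in \eqref{eq:almost} and use \eqref{eq:eta}:
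\[
\tfrac12\sum_\lambda|c_\lambda|^2\le C\|u\|^2+\tfrac14\sum_\lambda|c_\lambda|^2 .
\]
This is the lower bound in \eqref{eq:riesz}, and Theorem~\ref{thm:main} is proved. \qed

\section{Stability across levels: non-self-adjoint elliptic operators}\label{sec:pde}

Bases adapted exactly to $\cL$ have exponential tails, so Theorem~\ref{thm:main} does not cover them. Lemma~\ref{lem:tree} still applies. This time the number of eigenvalues is controlled by the codimension of $W_R$ instead of the dimension of $V_R$.

\subsection{Construction of the bases and the main estimate}

Let $D\subset\R^d$ be an open Lipschitz polytope of diameter at most $1$. Write $|u|_{p,S}$ for the $H^p(S)$ seminorm, and give $H=H_0^k(D)$ the norm $\|u\|_H=|u|_{k,D}$. Put
\[
B(u,v)=\sum_{|\sigma|,|\gamma|\le k}\int a_{\sigma\gamma}D^\gamma u\,\overline{D^\sigma v}.
\]
The coefficients are complex and measurable. We assume only that
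\begin{equation}\label{eq:coercive}
|a_{\sigma\gamma}|\le a_{\max},\qquad\re B(u,u)\ge a_{\min}\|u\|_H^2\quad(u\in H),
\end{equation}
with $a_{\min}>0$. The adjoint form $B^*(u,v)=\overline{B(v,u)}$ satisfies the same conditions.

Let $h_j=2^{-j}$ and $\cT_0=\{D\}$. For $j\ge1$, let $\cT_j$ be nested partitions of $D$ into simplices or parallelepipeds of diameter at most $h_j$, each containing a ball of diameter $\delta h_j$. Constants in this section depend only on $d,k,D,\delta,a_{\min},a_{\max}$.

Let $\cP_p$ denote the polynomials of degree at most $p$. Put $\Phi_0=\{0\}$, and for $j\ge1$ let $\Phi_j$ consist of the functions that belong to $\cP_{k-1}$ on each patch of $\cT_j$. Choose an $L^2$-orthonormal basis $\{\varphi_\lambda:|\lambda|=j\}$ of $\Phi_{j+1}\ominus\Phi_j$, with each $\varphi_\lambda$ supported in one patch $\tau_\lambda\in\cT_j$. Fix $x_\lambda\in\tau_\lambda$, and put
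\[
\cW_j=\{w\in H:w\perp\Phi_j\text{ in }L^2(D)\},\qquad
\|u\|_{j,S}^2=\sum_{p=0}^kh_j^{2(p-k)}|u|_{p,S\cap D}^2,\qquad\|u\|_j=\|u\|_{j,D}.
\]

We need two standard facts. First, $|w|_{p,\tau}\le Ch_j^{k-p}|w|_{k,\tau}$ if $w\perp\cP_{k-1}$ on $\tau\in\cT_j$ and $j\ge1$ \cite[Theorem 3.1]{HZ}. Together with Friedrichs' inequality for $j=0$, this gives
\begin{equation}\label{eq:poincare}
\|w\|_j\le C\|w\|_H\qquad(w\in\cW_j).
\end{equation}
Second, there are linear maps $T_j:L^2(D)\to H$ such that
\begin{equation}\label{eq:bubble}
u-T_ju\perp\Phi_j,\qquad\|T_ju\|_{j,\tau}\le Ch_j^{-k}\|u\|_{L^2(\tau)}\quad(\tau\in\cT_j),
\end{equation}
and $T_ju=0$ on $\tau$ whenever $u\perp\cP_{k-1}$ on $\tau$. Take $T_0=0$. For $j\ge1$, rescale a fixed nonnegative smooth bump to a function $\chi_\tau$ supported in the ball inside $\tau$. Put $T_ju=\chi_\tau p$ on $\tau$, where $p\in\cP_{k-1}$ is chosen to match the moments of $u$. The bound follows from scaling and the equivalence of norms on $\cP_{k-1}$.

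For $|\lambda|=j$, define $\psi_\lambda$ and $\tilde\psi_\lambda$ by
\begin{align}
\psi_\lambda-h_j^kT_{j+1}\varphi_\lambda&\in\cW_{j+1},& B(\psi_\lambda,w)&=0&&(w\in\cW_{j+1}),\label{eq:psi}\\
\tilde\psi_\lambda&\in\cW_j,& B(w,\tilde\psi_\lambda)&=h_j^{-k}(w,\varphi_\lambda)&&(w\in\cW_j).\label{eq:psitilde}
\end{align}
Both problems are uniquely solvable by the Lax--Milgram lemma. The first condition in \eqref{eq:psi} means that
\begin{equation}\label{eq:moments}
(\psi_\lambda,\varphi_\nu)=h_j^k\delta_{\lambda\nu}\qquad(|\nu|\le j).
\end{equation}
In particular, $\psi_\lambda\in\cW_j$. If $B$ is Hermitian, then $\psi_\lambda$ minimizes the energy subject to \eqref{eq:moments}, as in \cite{Ow,HZ}.

\begin{theorem}\label{thm:pde}
Assume \eqref{eq:coercive}. There are $C,c>0$ such that the following hold.
\begin{enumerate}
\item[1.] $B(\psi_\nu,\tilde\psi_\lambda)=\delta_{\nu\lambda}$ for all $\nu$ and $\lambda$.
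\item[2.] For $t\ge0$ and $S=D\setminus Q(x_\lambda,t)$, we have $|\psi_\lambda|_{k,S}+|\tilde\psi_\lambda|_{k,S}\le Ce^{-ct/h_{|\lambda|}}$.
\item[3.] For $j\ge1$, the operator $\mathcal K_jf=\sum_{|\lambda|<j}(f,\tilde\psi_\lambda)\psi_\lambda$ satisfies
\[
\|\cL^{-1}-\mathcal K_j\|_{L^2\to H}\le Ch_j^k,\qquad\|\cL^{-1}-\mathcal K_j\|_{L^2\to L^2}\le Ch_j^{2k}.
\]
Every operator of the same rank has error at least $ch_j^{2k}$ in the second norm.
\item[4.] Both $\{\psi_\lambda\}$ and $\{\tilde\psi_\lambda\}$ are Riesz bases of $H$, with constant $C$ in \eqref{eq:riesz}.
\end{enumerate}
\end{theorem}

\subsection{Approximation by local solutions}

For a cube $R\subset D$, a function $g\in H^k(R)$ is a \emph{solution in $R$} if $B(g,v)=0$ for all $v\in H_0^k(R)$. We write $\ell(R)$ for the side length of $R$.

\begin{lemma}\label{lem:localsol}
There is $\ell_*\in(0,1]$ with the following property. Let $R_0\subset D$ be a cube with $\ell(R_0)\le\ell_*$, and let $u\in H^k(R_0)$. Then in every dyadic subcube $R$ of $R_0$ there is a solution $u_R$, such that
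\[
\sum_R\ell(R)^{-2k}\|u-u_R\|_{L^2(R)}^2\le C\|\bD u\|_{L^2(R_0)}^2 .
\]
\end{lemma}

\begin{proof}
Take $X=L^2(R_0;\C^M)$ with $M=\dim\cP_k$, and let $\cR_j$ be the $j$th dyadic generation in $R_0$. Put
\[
V_R=\{1_R\bD g:g\text{ is a solution in }R\},
\]
and let $W_R$ be the space of fields supported in $R$ with mean zero. These spaces are closed and satisfy \eqref{eq:nest}. We have $\Pi_R=1_R-A_R$, where $A_R$ is the orthogonal projection onto the fields that are constant on $R$ and zero elsewhere.

We claim that
\begin{equation}\label{eq:gap}
\|E_R\xi\|\ge c\|\xi\|\qquad\text{whenever }\xi=A_R\xi .
\end{equation}
For $p\in\cP_k$, repeated use of Poincar\'e's inequality gives $\|\bD p\|_R\le C\|A_R\bD p\|$. By counting dimensions, there is $p\in\cP_k$ with $A_R\bD p=\xi$. Choose $w\in H_0^k(R)$ so that $p+w$ is a solution in $R$. By \eqref{eq:coercive} and Friedrichs' inequality,
\[
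\|\bD w\|_R\le C\|\xi\|,\qquad\|w\|_{L^2(R)}\le C\ell_*^k\|\xi\| .
\]
All derivatives $D^\sigma w$ with $1\le|\sigma|\le k$ have mean zero. Hence $|(\bD(p+w),\xi)|\ge\frac12\|\xi\|^2$ if $\ell_*$ is small. Since $\|\bD(p+w)\|_R\le C\|\xi\|$, this proves \eqref{eq:gap}.

On $V_R$ we have $I-M_R=E_RA_RE_R$. Its nonzero eigenvalues are those of $A_RE_RA_R$. There are at most $M$ of them, and by \eqref{eq:gap} they are at least $c^2$. So Lemma~\ref{lem:tree} applies with $\theta=1$, $f=\bD u$ and $n=M+1$.

Write $g_R=1_R\bD u_R$, and put
\[
g^{(j)}=\sum_{R\in\cR_j}g_R,\qquad A^{(j)}=\sum_{R\in\cR_j}A_R .
\]
These objects do not depend on $J$. Letting $J\to\infty$ in \eqref{eq:tree}, we get
\begin{equation}\label{eq:increments}
\sum_j\|g^{(j+1)}-g^{(j)}\|^2\le C\|f\|^2 .
\end{equation}
At $s=-1$, equation \eqref{eq:normal} reads $E_RA_R(f-g_R)=0$. By \eqref{eq:gap}, it follows that $A^{(j)}f=A^{(j)}g^{(j)}$ for all $j$.

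Thus all derivatives of $u-u_R$ of order at most $k$ have mean zero on $R\in\cR_j$. Apply Poincar\'e's inequality $k-1$ times, and then apply the multiscale Poincar\'e inequality \eqref{eq:msp} to the derivatives of order $k-1$. The result is
\[
\ell(R)^{-k}\|u-u_R\|_{L^2(R)}\le C\sum_{i\ge0}2^{-i}\|A^{(j+i)}(f-g^{(j)})\|_R\le C\sum_{i\ge0}2^{-i}\|g^{(j+i)}-g^{(j)}\|_R .
\]
By Minkowski's inequality and \eqref{eq:increments}, the $\ell^2$ norm of the right side over all $R$ is at most $C\sum_ii2^{-i}\|f\|$.
\end{proof}

\begin{proposition}\label{prop:bessel}
For $j\ge0$, let $z_j\in\cW_j$ satisfy $\|z_j\|_H\le1$ and $B(w,z_j)=0$ for all $w\in\cW_{j+1}$. Then
\[
\sum_j|B(u,z_j)|^2\le C\|u\|_H^2\qquad(u\in H).
\]
\end{proposition}

\begin{proof}
The number of levels with $h_j>\ell_*$ is bounded, so we may ignore them. Extend $u$ by zero outside $D$.

For $t\in\{0,\frac13\}^d$, the cubes $h_j(y+(-1)^jt+[0,1)^d)$, $y\in\Z^d$, form a nested dyadic grid. Every open cube of radius $h_j/6$ lies in a cube of side $h_j$ from one of these $2^d$ grids. In each grid, apply Lemma~\ref{lem:localsol} to the maximal cubes that lie in $D$ and have side at most $\ell_*$. For cubes not contained in $D$, put $u_R=0$. Define
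\[
\epsilon_j^2=h_j^{-2k}\sum_{\ell(R)=h_j}\|u-u_R\|_{L^2(R)}^2,
\]
where $R$ runs through all the grids.

The cubes not contained in $D$ contribute at most $C\int_D|u|^2\dist(x,\partial D)^{-2k}\,dx$ to $\sum_j\epsilon_j^2$. By Hardy's inequality in $H_0^k$ of a bounded Lipschitz domain \cite[Section 1.4.4]{Gr}, this integral is at most $C\|u\|_H^2$. Therefore
\[
\sum_j\epsilon_j^2\le C\|u\|_H^2 .
\]
It remains to prove that $|B(u,z_j)|\le C\epsilon_j$.

Fix $j$ and write $h=h_j$. Let $x_a$ run through $\frac h{24}\Z^d$. Take a smooth partition of unity $\{\chi_a\}$ with $\supp\chi_a\subset Q_a:=Q(x_a,h/24)$ and $|D^\sigma\chi_a|\le Ch^{-|\sigma|}$. Choose a grid cube $R_a$ of side $h$ that contains the interior of $Q(x_a,h/6)$. Each cube is chosen a bounded number of times. Put $u_a=u_{R_a}$ and
\[
v=\sum_a\chi_au_a\in H .
\]
Then $\|u-v\|_{L^2}\le Ch^k\epsilon_j$. Since $(I-T_{j+1})(u-v)\in\cW_{j+1}$, estimate \eqref{eq:bubble} gives
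\begin{equation}\label{eq:first}
|B(u-v,z_j)|=|B(T_{j+1}(u-v),z_j)|\le C\epsilon_j .
\end{equation}

Suppose that $Q_a$ meets $Q_b$. Then the interior $U_a$ of $Q(x_a,h/12)$ lies in $R_a\cap R_b$. Either $u_a=u_b=0$, or else $U_a\subset D$ and $u_b-u_a$ is a solution in $U_a$. By Caccioppoli's inequality \eqref{eq:cacc},
\[
\|u_b-u_a\|_{j,Q_a}\le Ch^{-k}\big(\|u-u_a\|_{L^2(R_a)}+\|u-u_b\|_{L^2(R_b)}\big).
\]
On $Q_a$ we have $v-u_a=\sum_b\chi_b(u_b-u_a)$, and so $\sum_a\|v-u_a\|_{j,Q_a}^2\le C\epsilon_j^2$. Moreover, $B(u_a,\chi_az_j)=0$. Hence, by \eqref{eq:poincare},
\[
|B(v,z_j)|=\Big|\sum_aB(v-u_a,\chi_az_j)\Big|\le C\sum_a\|v-u_a\|_{j,Q_a}\|z_j\|_{j,Q_a}\le C\epsilon_j .
\]
Together with \eqref{eq:first}, this completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pde}}

\emph{Item 1.} If $|\nu|\ge|\lambda|$, take $w=\psi_\nu$ in \eqref{eq:psitilde} and use \eqref{eq:moments}. If $|\nu|<|\lambda|$, then $\tilde\psi_\lambda\in\cW_{|\nu|+1}$, and \eqref{eq:psi} applies.

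\emph{Item 2.} Let $|\lambda|=j$. Apply Lemma~\ref{lem:decay} to $\tilde\psi_\lambda$, with the form $B^*$ on level $j$. For $\psi_\lambda$, note that $b=h_j^kT_{j+1}\varphi_\lambda$ is supported in $Q(x_\lambda,h_j)$ and satisfies $\|b\|_{j+1}\le C$. Apply Lemma~\ref{lem:decay} to $\psi_\lambda-b$ on level $j+1$.

\emph{Item 3.} Let $u=\cL^{-1}f$. The moment conditions \eqref{eq:moments} are triangular, so we can write
\[
u=\sum_{|\lambda|<j}c_\lambda\psi_\lambda+e,\qquad e\in\cW_j .
\]
For $|\lambda|<j$ we have $B(e,\tilde\psi_\lambda)=0$ and $B(\psi_\lambda,e)=0$. Hence $c_\lambda=(f,\tilde\psi_\lambda)$ and $B(e,e)=(f,e)$. Both upper bounds now follow from \eqref{eq:coercive} and the inequality $\|e\|_{L^2}\le Ch_j^k\|e\|_H$.

For the lower bound, note that the rank is $n\le Ch_j^{-d}$. Place $n+1$ disjoint copies of a smooth bump, of width comparable to $h_j$, in $D$. An operator of rank $n$ annihilates some $f$ in their span with $\|f\|_{L^2}=1$. This function satisfies $\|f\|_H\le Ch_j^{-k}$. For $u=\cL^{-1}f$ we get
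\[
1=B(u,f)\le Ch_j^{-k}\|u\|_H,\qquad\|u\|_{L^2}\ge\re B(u,u)\ge ch_j^{2k}.
\]

\emph{Item 4.} Fix $j$ and coefficients with $\sum_{|\lambda|=j}|c_\lambda|^2=1$. Let $\varphi$, $z$ and $\tilde z$ be the corresponding combinations of the $\varphi_\lambda$, $\psi_\lambda$ and $\tilde\psi_\lambda$. Then $z,\tilde z\in\cW_j$, and $B(z,w)=B(w,\tilde z)=0$ for $w\in\cW_{j+1}$. Also
\[
B(z,z)=B(z,h_j^kT_{j+1}\varphi),\qquad B(\tilde z,\tilde z)=h_j^{-k}(\tilde z,\varphi).
\]
By \eqref{eq:coercive}--\eqref{eq:bubble}, $\|z\|_H+\|\tilde z\|_H\le C$.

Given $u\in H$, choose the coefficients on each level to maximize $|B(u,\tilde z)|$, and apply Proposition~\ref{prop:bessel}. Then do the same with $B^*$ and $z$. This gives
\[
\sum_\lambda|B(u,\tilde\psi_\lambda)|^2\le C\|u\|_H^2,\qquad\sum_\lambda|B(\psi_\lambda,u)|^2\le C\|u\|_H^2 .
\]
For a finite sum $u=\sum c_\lambda\psi_\lambda$, the first inequality and item 1 give the lower bound in \eqref{eq:riesz}. The second gives the upper bound, because $a_{\min}\|u\|_H^2\le|\sum c_\lambda B(\psi_\lambda,u)|$.

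The family $\{\psi_\lambda\}$ is complete by item 3, since $\cL^{-1}L^2(D)$ is dense in $H$. Finally, $B$ identifies $H$ isomorphically with its dual, and under this identification $\{\tilde\psi_\lambda\}$ is the dual Riesz basis. \qed

\subsection{Dependence on the coefficients}

The next statement includes real symmetric coefficients, but even then its proof passes through complex ones.

\begin{corollary}\label{cor:lip}
Let $a$ and $a'$ satisfy \eqref{eq:coercive}, and let $\psi_\lambda[a]$ and $\psi_\lambda[a']$ be the corresponding functions \eqref{eq:psi}. Then
\[
\Big\|\sum_\lambda c_\lambda(\psi_\lambda[a]-\psi_\lambda[a'])\Big\|_H\le C\|a-a'\|_{L^\infty}\Big(\sum_\lambda|c_\lambda|^2\Big)^{1/2}.
\]
\end{corollary}

\begin{proof}
We may assume that $a\ne a'$, that the sum is finite, and that $\sum|c_\lambda|^2=1$. There is $c_0>0$ such that $a+\zeta(a'-a)$ satisfies \eqref{eq:coercive}, with constants $a_{\min}/2$ and $2a_{\max}$, on the complex disk $|\zeta|<c_0/\|a-a'\|_{L^\infty}$. On this disk, the function $F(\zeta)=\sum c_\lambda\psi_\lambda[a+\zeta(a'-a)]$ is holomorphic, and $\|F\|_H\le C$ by Theorem~\ref{thm:pde}. If the disk contains $1$, apply the Schwarz lemma to $F-F(0)$. Otherwise $\|a-a'\|_{L^\infty}\ge c_0$, and the triangle inequality suffices.
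\end{proof}

\begin{remark}\label{rem:kato}
We indicate the connection with the Kato problem, which is not used elsewhere in the paper. The spaces $\spn\{\psi_\lambda:|\lambda|<j\}=\cL^{-1}\Phi_j$ satisfy Jackson and Bernstein inequalities between $L^2$ and $\operatorname{dom}\cL$. By standard interpolation theory, $\{\psi_\lambda\}$ is then a Riesz basis of $(L^2,\operatorname{dom}\cL)_{1/2,2}=\operatorname{dom}\cL^{1/2}$. So item 4 is equivalent to $\operatorname{dom}\cL^{1/2}=H_0^k(D)$. Where this identity is known, it offers a second route to item 4. Conversely, Lemma~\ref{lem:tree} gives a route to the identity without Carleson measures or stopping times.
\end{remark}

\section{Examples}

\subsection{Lifted wavelets}

Lifting steps with local stencils preserve biorthogonality and locality \cite{Sw}. Suppose that a bounded number of such steps is applied on each level, starting from a local system. By Corollary~\ref{cor:wavelets}, the resulting normalized wavelets satisfy \eqref{eq:riesz} as soon as the products $\|\phi_{j,\alpha}\|\|\tilde\phi_{j,\alpha}\|$ and $\|\psi_\lambda\|\|\tilde\psi_\lambda\|$ are bounded. On a finite grid, these are weighted norms of individual columns and rows of the partial transforms. The smoothness of the subdivision limits plays no role.

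\subsection{Bounded wavelets in weighted spaces}

Consider a scalar local biorthogonal wavelet system for Lebesgue measure on $\R^d$. Suppose that $\|\phi_{j,\alpha}\|_\infty\|\tilde\phi_{j,\alpha}\|_\infty$ and $\|\psi_\lambda\|_\infty\|\tilde\psi_\lambda\|_\infty$ are at most $Kh_j^{-d}$ on level $j$. Let $w$ be a Muckenhoupt $A_2$ weight. In $L^2(w)$ the dual functions are $\tilde\phi_{j,\alpha}/w$ and $\tilde\psi_\lambda/w$, and the products of the norms are at most $CK[w]_{A_2}^{1/2}$.

By Corollary~\ref{cor:wavelets}, all sign changes of the wavelet coefficients are bounded in $L^2(w)$, with a bound that depends on $w$ only through $[w]_{A_2}$. Rubio de Francia's theorem \cite{RdF} extends any such family of inequalities to $L^p(w)$ for $1<p<\infty$ and $w\in A_p$. So size conditions alone make the wavelets an unconditional basic sequence in all these spaces.

\subsection{The local dimension must be bounded}

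Take a normalized conditional Schauder basis of a Hilbert space \cite{Ba}. Map the span of its first $J$ vectors isometrically into $L^2(Q(0,h_J/2))$, and place these vectors in order on the levels $0,\dots,J-1$. Then (L1), (S1) and (S2) hold with constants independent of $J$. The best constant in \eqref{eq:riesz} nevertheless tends to infinity with $J$. Hence (L2) cannot be removed from Theorem~\ref{thm:main}.

\section{Concluding remarks}

For local multiresolution bases, stability across all levels follows from stability on each level, in any local Hilbert norm. The same mechanism gives a stable, localized and optimally compressing diagonalization of coercive elliptic operators without symmetry.

Three limitations remain. First, our constants are large, since the interpolation in Lemma~\ref{lem:tree} costs at least an exponential factor in the local dimension. Second, Theorem~\ref{thm:main} is a criterion. For coefficients of high contrast, one must still construct nested local spaces that satisfy (S1) and (S2) with a good constant. Third, Theorem~\ref{thm:main} requires strict locality of both the functions and the coefficient functionals. We have treated decaying tails only for the bases of Section~\ref{sec:pde}, and we do not know whether they can be allowed for an arbitrary measure.

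\appendix

\section{Exponential decay}

We use the classical method of conjugation by an exponential weight.

\begin{lemma}\label{lem:decay}
Let $w\in\cW_j$, and suppose that $|B(w,v)|\le N\|v\|_{j,Q(x_0,2h_j)}$ for all $v\in\cW_j$. Then $\|w\|_{j,D\setminus Q(x_0,t)}\le CNe^{-ct/h_j}$ for $t\ge0$.
\end{lemma}

\begin{proof}
Write $h=h_j$. For $0<\alpha\le1$, put $\zeta(x)=\exp\big(\alpha(1+|x-x_0|_2^2/h^2)^{1/2}\big)$, where $|\cdot|_2$ is the Euclidean norm. Then $|D^\sigma\zeta^{\pm1}|\le C\alpha h^{-|\sigma|}\zeta^{\pm1}$ for $1\le|\sigma|\le k$. By the Leibniz rule,
\begin{equation}\label{eq:conj}
|B(\zeta^{-1}z,\zeta z')-B(z,z')|\le C\alpha\|z\|_j\|z'\|_j\qquad(z,z'\in H).
\end{equation}
Let $z=\zeta w$ and $y=\zeta^{-1}T_j(\zeta^2w)$. On each patch, $\zeta$ equals a constant times $1+O(\alpha)$, and $T_j$ annihilates constant multiples of $w$. Hence \eqref{eq:bubble} gives
\[
\|T_jz\|_j+\|y\|_j\le C\alpha\|z\|_j .
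\]
Applying \eqref{eq:poincare} to $z-T_jz$, we obtain $\|z\|_j\le C\|z\|_H$ for small $\alpha$.

Now test with $v=\zeta(z-y)\in\cW_j$. By \eqref{eq:conj}, for a sufficiently small fixed $\alpha$,
\[
\re B(w,v)\ge a_{\min}\|z\|_H^2-C\alpha\|z\|_j^2\ge c\|z\|_j^2 .
\]
Since $\zeta\le C$ on $Q(x_0,2h)$, the hypothesis gives $|B(w,v)|\le CN\|z\|_j$. Thus $\|z\|_j\le CN$. Outside $Q(x_0,t)$ we have $\zeta^{-1}\le e^{-\alpha t/h}$, and the Leibniz rule for $w=\zeta^{-1}z$ completes the proof.
\end{proof}

\section{Two known inequalities}

\subsection{The multiscale Poincar\'e inequality}

This inequality comes from quantitative homogenization \cite{AKM}. In the notation of Lemma~\ref{lem:localsol}, let $R\in\cR_j$, and let $v\in H^1(R)$ have mean zero. Then
\begin{equation}\label{eq:msp}
\|v\|_R\le C\ell(R)\sum_{i\ge0}2^{-i}\|A^{(j+i)}\nabla v\|_R .
\end{equation}
To prove it, solve $-\Delta y=v$ in $R$ with Neumann boundary conditions. The cosine expansion gives $\|\nabla y\|_R\le\ell(R)\|v\|_R$ and $\|\nabla^2y\|_R\le\|v\|_R$. On $R$, expand
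\[
\nabla y=A^{(j)}\nabla y+\sum_{i\ge1}(A^{(j+i)}-A^{(j+i-1)})\nabla y .
\]
The $i$th term is constant on the cubes of $\cR_{j+i}$. By Poincar\'e's inequality, its norm is at most $C2^{-i}\ell(R)\|v\|_R$. Inserting the expansion into $\|v\|_R^2=(\nabla v,\nabla y)_R$ proves \eqref{eq:msp}.

\subsection{Caccioppoli's inequality}

Let $y$ be a solution in an open cube $U\subset D$ of radius $h_j/12$, and let $Q$ be the concentric cube of half the radius. Then
\begin{equation}\label{eq:cacc}
\|y\|_{j,Q}\le Ch_j^{-k}\|y\|_{L^2(U)} .
\end{equation}
To prove it, take $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$, $\chi=1$ on $Q$ and $|D^\sigma\chi|\le Ch_j^{-|\sigma|}$. Put $N_p=h_j^{p-k}\|\chi^p\nabla^py\|_{L^2(U)}$ for $0\le p\le k$.

Compare $B(\chi^ky,\chi^ky)$ with $B(y,\chi^{2k}y)=0$. In every term of the difference, at least one derivative falls on $\chi$. By \eqref{eq:coercive},
\[
N_k^2\le C\sum_{p+q<2k}N_pN_q .
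\]
Integration by parts gives $N_p^2\le CN_{p-1}(N_p+N_{p+1})$ for $1\le p<k$. By induction and Young's inequality, $N_p\le\varepsilon N_k+C_\varepsilon N_0$ for $p<k$ and every $\varepsilon>0$. Hence $N_p\le CN_0$ for all $p\le k$, which is \eqref{eq:cacc}.

\end{document}
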